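\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{On mesh relations in categories with almost split sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over an algebraically closed field of characteristic different from 2, 3 and 5 we prove that the module category of every finite dimensional algebra is, modulo its infinite radical, the mesh category of its Auslander-Reiten quiver. The underlying theorem also applies to orders and to triangulated categories. In particular an order of finite lattice type is determined by its Auslander-Reiten quiver. In every characteristic the obstructions are located in the $\tau$-periodic points.
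\end{abstract}

\section*{Introduction}

A representation-finite algebra over an algebraically closed field of characteristic different from 2 is standard: its indecomposable modules form the mesh category of its Auslander-Reiten quiver. This theorem of Bautista, Gabriel, Roiter and Salmer\'on \cite{BGRS} (see also \cite{BG,BrG}) reduces such algebras to finite combinatorial data. Its proof rests on a close study of ray categories. The classification of the non-deep contours and the proof of their disjointness were shortened by Bongartz in \cite{mild}, and \cite{survey} gives an account of the whole argument. One kind of contour, the penny-farthing, is responsible for Riedtmann's non-standard algebras in characteristic 2 \cite{Rmany}.

Ray categories are attached to distributive algebras, so this method does not reach orders, triangulated categories or the Auslander-Reiten components of an arbitrary algebra. The general result available there is due to Igusa and Todorov \cite{IT} and to Iyama \cite{Iy}: the graded category associated with the radical filtration is a mesh category. The passage from the graded category to the category itself has been made in special situations, for example for preprojective components \cite{Ri}, for certain components with sections \cite{LP}, and for finite triangulated categories whose quiver is large enough \cite{Am}.

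Here we make this passage in general, provided the characteristic is not 2, 3 or 5. None of these primes can be admitted in the general statement. We also show, in every characteristic, that a category with a given Auslander-Reiten quiver is determined up to completion by its periodic part. The idea is that an error in one mesh relation can be moved to a neighbouring mesh by changing irreducible morphisms. An error that is moved again and again disappears unless it involves only periodic points. What remains is a short calculation with twisted traces on preprojective algebras of Dynkin type. No contours and no lists of critical algebras are needed.

Several ingredients are borrowed. Periodic points are treated by the methods of Riedtmann \cite{Rcov} and of Happel, Preiser and Ringel \cite{HPR}. Their separation from the other points already occurs in the study of fundamental groups in \cite{BG}. Improving relations by successive substitutions is familiar from \cite{DWZ} and from the deformed preprojective algebras of \cite{BES}. The untwisted traces on preprojective algebras were determined in \cite{MOV,Sch}, and Kaplan \cite{Ka} related them to the comparison of additive and multiplicative preprojective algebras. We include a direct calculation because we need the twisted case as well.

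\section{Reminder on $\tau$-categories and statement of the results}

Throughout, $k$ is an algebraically closed field of characteristic $p\geq 0$. Paths and morphisms are composed from right to left. Let $\C$ be a $k$-linear additive category in which each object is a finite direct sum of objects having local endomorphism algebras with residue field $k$. We denote its radical by $R$ and put $R^\infty=\bigcap_n R^n$. The \emph{completion} $\hat\C$ has one indecomposable from each isomorphism class as objects, and $\hat\C(X,Y)=\varprojlim \C(X,Y)/R^n(X,Y)$.

A \emph{sink map} for an indecomposable $X$ is a right minimal morphism $\mu_X:\vartheta X\to X$ in $R$ through which all morphisms in $R$ ending in $X$ factor. Its components starting in the copies of an indecomposable $Y$ form a basis of $R(Y,X)/R^2(Y,X)$, and
\[
R^n(-,X)=\mu_XR^{n-1}(-,\vartheta X)\qquad(n\geq1).
\]
\emph{Source maps} are defined dually. We call $\C$ a \emph{$\tau$-category} (compare \cite{Iy}) if the following holds:
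\begin{enumerate}[a)]
\item Each indecomposable has a sink map and a source map.
\item If $\mu_X$ is not a monomorphism, there are an indecomposable $\tau X$ and a source map $\nu_X:\tau X\to\vartheta X$ such that $\nu_X$ is a weak kernel of $\mu_X$ and $\mu_X$ is a weak cokernel of $\nu_X$.
\end{enumerate}
In b) the objects $X$ and $\tau X$ determine each other. We call $X$ \emph{projective} if $\mu_X$ is a monomorphism. The category is \emph{stably finite} if its morphism spaces are finite dimensional modulo the morphisms factoring through sums of projectives. The main examples of stably finite $\tau$-categories are:
\begin{itemize}
\item the finite dimensional modules over a finite dimensional algebra;
\item the lattices over a $k[[t]]$-order in a semisimple $k((t))$-algebra \cite{Au};
\item the Hom-finite Krull-Schmidt triangulated categories with Auslander-Reiten triangles.
\end{itemize}

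The Auslander-Reiten quiver $Q$ has the objects of $\hat\C$ as points and $\dim R(Y,X)/R^2(Y,X)$ arrows from $Y$ to $X$. It is locally finite, and loops and multiple arrows are allowed. For each non-projective $X$ and each $Y$ we fix a bijection $\sigma$ from the arrows $Y\to X$ to the arrows $\tau X\to Y$. The \emph{mesh relation} in $X$ is
\[
m_X=\sum_a a\cdot\sigma a,
\]
where $a$ runs through the arrows ending in $X$. The \emph{mesh category} $k(Q)$ is the linear path category of $Q$ modulo all $m_X$. It is graded by the length of paths, and $\hat k(Q)$ denotes its completion.

A point $X$ is \emph{periodic} if $\tau^rX=X$ for some $r\geq1$. The \emph{periodic components} are the connected components of the full subquiver of periodic points, where $X$ and $\tau X$ count as connected. Their tree class is recalled in section 2.1. All isomorphisms between categories with the same quiver are $k$-linear and fix the points.

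Our main result is the following standardness theorem.

\begin{theorem}\label{standard}
Let $\C$ be a stably finite $\tau$-category with Auslander-Reiten quiver $Q$. Then $\hat\C\simeq\hat k(Q)$ holds in each of the following cases:
\begin{enumerate}[a)]
\item $p\notin\{2,3,5\}$.
\item $p\in\{3,5\}$, and $\tau^8X\neq X$ for all points $X$ in periodic components of tree class $E_6$, $E_7$ or $E_8$.
\item $p$ is arbitrary, and each periodic component has the form $\Z A_m/\langle\tau^r\rangle$ with $1\leq m\leq\infty$.
\end{enumerate}
\end{theorem}

Case c) includes all categories without periodic points. For the remaining cases let $\C^\circ$ be the quotient of $\hat\C$ by the closed ideal generated by the identities of the non-periodic points. It splits into one factor for each periodic component. We have the following localization theorem.

\begin{theorem}\label{local}
Let $p$ be arbitrary, and let $\C_1$ and $\C_2$ be stably finite $\tau$-categories with the same Auslander-Reiten quiver. Then $\hat\C_1\simeq\hat\C_2$ holds if and only if $\C_1^\circ\simeq\C_2^\circ$.
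\end{theorem}

For the three classes of examples we obtain:

\begin{theorem}\label{appl}
Assume $p\notin\{2,3,5\}$.
\begin{enumerate}[a)]
\item For each finite dimensional algebra $A$, the category of indecomposable $A$-modules modulo $R^\infty$ is isomorphic to the mesh category of the Auslander-Reiten quiver. In particular each generalized standard component, i.e.\ each component on which $R^\infty$ vanishes, is standard.
\item If $k$ is uncountable, this isomorphism lifts to a functor from the mesh category to the category of $A$-modules.
\item Two basic $k[[t]]$-orders of finite lattice type in semisimple algebras are isomorphic as $k$-algebras as soon as their Auslander-Reiten quivers are isomorphic. Each such order is the completion of a positively graded algebra defined over the prime field.
\item In a Hom-finite Krull-Schmidt triangulated category with finitely many indecomposables, these form the mesh category of the Auslander-Reiten quiver.
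\end{enumerate}
\end{theorem}

For representation-finite $A$, part a) is contained in \cite{BGRS}, where only $p\neq2$ is needed.

We close this section by describing $\hat\C$ by generators and relations. Let $\PP$ be the completed path category of $Q$. Its morphisms are possibly infinite linear combinations of paths, and $J^n$ is the ideal of those involving only paths of length at least $n$. A \emph{substitution} is a continuous automorphism of $\PP$ fixing the points. It is given by any choice of images in $J$ for the arrows that is invertible modulo $J^2$.

A \emph{system} is a family of elements $r_X\in J^2(\tau X,X)$, one for each non-projective $X$, with the following property: for each $Y$, the coefficients in $r_X$ of the paths $ab$ with $b:\tau X\to Y$ and $a:Y\to X$ form an invertible matrix. The closed ideal $I(r)$ generated by a system consists of the possibly infinite linear combinations of the products $vr_Yw$ with paths $v,w$. Indeed, between two given points these combinations form the image of a product of copies of $k$ under a continuous linear map, and such an image is closed. The mesh relations form a system $m$, and $\hat k(Q)=\PP/I(m)$.

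\begin{lemma}\label{pres}
\begin{enumerate}[a)]
\item There is a system $r$ with $\hat\C\simeq\PP/I(r)$.
\item Let $r$ be a system. Any family of elements $s_X\in I(r)(\tau X,X)$ with $s_X\notin J^3$, one for each non-projective $X$, generates $I(r)$ as a closed ideal.
\end{enumerate}
\end{lemma}

Proof: a) Send the arrows ending in $X$ to the components of $\mu_X$. This defines a continuous functor $F:\PP\to\hat\C$. By the formula for $R^n(-,X)$, it maps $J^n$ onto the completion $\hat R^n$ of $R^n$ for each $n\geq 0$. Lift the components of $\nu_X$ to elements $\nu_a\in J$ and put $r_X=\sum a\nu_a$. Then $Fr_X=0$, and $r$ is a system because $\nu_X$ is a source map.

We show by induction on $n$ that $F\rho\in\hat R^n$ implies $\rho\in I(r)+J^n$. This is clear for $n\leq1$. For $n\geq2$ we may assume that $\rho=\sum a\rho_a$ is a finite combination of non-trivial paths ending in $X$. Then $\mu_X(F\rho_a)_a=\mu_Xh$ for some $h\in R^{n-1}$. Hence $(F\rho_a)_a=h+\nu_Xu$ for some $u$, the last term being absent if $X$ is projective. Lift $u$ to $\tilde u\in\PP$. By induction each $\rho_a-\nu_a\tilde u$ lies in $I(r)+J^{n-1}$, and so $\rho$ lies in $I(r)+J^n$. Thus $I(r)$ is the kernel of $F$.

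b) Let $I'$ be the closed ideal generated by the $s_X$. We have $s_X=c_Xr_X+\delta_X$, where $\delta_X$ is a combination of products $vr_Yw$ with $v$ or $w$ non-trivial. Since $\delta_X\in J^3$, the scalar $c_X$ is not zero. Therefore $I(r)\subseteq I'+J^n$ implies $I(r)\subseteq I'+J^{n+1}$, and we get $I(r)=I'$.

\section{The proof of the standardness theorem}

\subsection{Periodic points and the quadratic terms}

Let $S$ be a connected $\tau$-stable set of periodic points, considered as a full subquiver of $Q$. A path $a_n\cdots a_1$ is \emph{sectional} if $\sigma a_{i+1}\neq a_i$ for all $i$. The sectional paths in $S$ starting in a fixed point are the points of an oriented tree $T$. Its underlying graph is the \emph{tree class} of $S$.

We recall Riedtmann's construction \cite{Rcov}, which uses only $\sigma$ and is not affected by loops or multiple arrows. Sending a sectional path to its end point extends to a map $\pi:\Z T\to S$ that commutes with $\tau$ and $\sigma$. This map is bijective on the arrows starting or ending in any given point. For each point $Z$ of $\Z T$, the sectional paths starting in $Z$ form a tree $T_Z$ with $\Z T_Z=\Z T$, and $\pi$ identifies $T_Z$ with the tree of sectional paths starting in $\pi Z$. Hence the group $G$ of automorphisms $g$ of $\Z T$ with $\pi g=\pi$ is transitive on the fibres of $\pi$.

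\begin{lemma}\label{dynkin}
If $S$ is finite, $T$ is a Dynkin diagram.
\end{lemma}

Proof: Let $\C_S$ be the quotient of $\C$ by the morphisms factoring through sums of indecomposables outside $S$. It is Hom-finite because $S$ contains no projective. For $Z,X\in S$ the sequence
\[
\C_S(Z,\tau X)\longrightarrow\C_S(Z,\vartheta X)\longrightarrow\C_S(Z,X)
\]
is exact. Indeed, suppose $\mu_Xh=vw$ factors through a sum of indecomposables outside $S$. Then $v=\mu_Xv'$, and $h-v'w$ factors through $\nu_X$. The cokernel of the second map is $k$ for $Z=X$ and $0$ otherwise. So the positive integers $\ell(X)=\sum_{Z\in S}\dim\C_S(Z,X)$ satisfy
\[
\ell(X)+\ell(\tau X)>\sum_{Y\to X}\ell(Y),
\]
the sum being taken over the arrows of $S$ ending in $X$.

Summing $\ell$ over a common period of $\tau$ and composing with $\pi$, we obtain a positive integral function $\lambda$ on $T$ with $2\lambda(i)>\sum_j\lambda(j)$, where $j$ runs through the neighbours of $i$. Such a function cannot be defined along an infinite ray, so the locally finite tree $T$ is finite. By Vinberg's criterion \cite{HPR}, a finite connected graph carrying such a function is a Dynkin diagram.

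\medskip
Consequently the sectional paths in a finite set of periodic points have bounded length. In particular there is at most one arrow from one periodic point to another, because two parallel arrows $a\neq a'$ would give the sectional paths $\cdots\sigma^{-2}a\cdot\sigma^{-1}a'\cdot a$.

\begin{lemma}\label{quadr}
For each system $r$ there are a linear substitution $\Phi$ and scalars $c_X\neq0$ with $c_X\Phi(r_X)\equiv m_X \bmod J^3$. The $c_X$, and the values of $\Phi$ on the arrows between periodic points, can be chosen so as to depend only on those terms of $r$ that run through periodic points only.
\end{lemma}

Proof: Consider the pairs $(Y,X)$ joined by at least one arrow $Y\to X$, and the partially defined injection $(Y,X)\mapsto(\tau X,Y)$. The orbit of a pair is a cycle if $X$ and $Y$ are both periodic. Otherwise it is a finite or infinite chain.

We first treat the cycles. For an arrow $a$ between periodic points, with end point $X$, let $\kappa_a\neq0$ be the coefficient of $a\cdot\sigma a$ in $r_X$. We have to solve the equations $c_X\lambda_a\lambda_{\sigma a}=\kappa_a^{-1}$ in $k^*$. Since $k^*$ is divisible, it suffices to show that the elements $[X]+[a]+[\sigma a]$ are linearly independent in the free abelian group on the points and arrows.

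A finite relation with coefficients $t_a$ satisfies $t_a+t_{\sigma^{-1}a}=0$ for all $a$, and $\sum t_a=0$ when $a$ runs through the arrows with a given end point. If $t_a\neq0$, there is therefore an arrow $a'\neq a$ with the same end point and with $t_{\sigma^{-1}a'}\neq0$. The path $\sigma^{-1}a'\cdot a$ is sectional. Repeating this step gives arbitrarily long sectional paths in a finite set of periodic points, which is impossible. So the equations have a solution. We put $\Phi(a)=\lambda_aa$, and $c_X=1$ for the points $X$ that do not occur.

On a chain we keep the arrows of one pair fixed and proceed in both directions. At each step one invertible matrix of coefficients has to be brought into a prescribed form. This is done by a base change among the arrows of the next pair.

\subsection{Traces}

Fix $n\geq3$. A \emph{$\tau$-cycle} is a path of length $n$ from some $\tau X$ to $X$. Let $u=(u_a)$ be a family in which $u_a$ is a linear combination of paths of length $n-1$ parallel to the arrow $a$. We put
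\[
d(u)_X=\sum_a\,(u_a\cdot\sigma a+a\cdot u_{\sigma a}),
\]
where $a$ runs through the arrows ending in $X$. Modulo $J^{n+1}$ this is the change of $m_X$ under the substitution $a\mapsto a+u_a$.

A \emph{trace} is a $k$-valued function $t$ with finite support on the $\tau$-cycles whose linear extension vanishes on all $d(u)$. Explicitly, for each arrow $a$ and each path $w$ of length $n-1$ parallel to $a$ we require
\begin{equation}\label{rot}
t(w\cdot\sigma a)+t(\sigma^{-1}a\cdot w)=0,
\end{equation}
where undefined terms are omitted. We call $t$ a \emph{mesh trace} if it also vanishes on the ideal generated by the mesh relations.

The domain and the codomain of $d$ are products of finite dimensional spaces, and each $d(u)_X$ involves only finitely many $u_a$. Thus $d$ is the transpose of a linear map between the direct sums of the dual spaces, and the transpose of an injective map is surjective. It follows that $d$ is surjective modulo the mesh ideal if all mesh traces of length $n$ vanish.

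\begin{lemma}\label{support}
All points on a $\tau$-cycle in the support of a trace are periodic.
\end{lemma}

Proof: Let $w=w_n\cdots w_1$ lie in the support. By (\ref{rot}) the rotated path $\tau^{-1}w_1\cdot w_n\cdots w_2$ is defined and lies in the support as well. Rotation is injective, so it permutes the finite support. Its $n$-th power is $\tau^{-1}$. Hence some power of $\tau$ fixes $w$.

\medskip
For a tree $T$ let $\Pi$ be the algebra spanned by the walks in $T$, modulo the relations saying that the closed walks of length 2 in any given point add up to zero. This is the preprojective algebra of $T$. Let $\gamma$ be an automorphism of $T$. A \emph{$\gamma$-trace} of length $n$ is a linear form $t$ on $\Pi$ that vanishes on all walks except those of length $n$ from a point $i$ to $\gamma i$, and that satisfies for these
\[
t(v_n\cdots v_1)=-t(\gamma(v_1)\,v_n\cdots v_2).
\]

\begin{lemma}\label{tree}
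Suppose there is a non-zero mesh trace of length $n\geq3$. Then there are a finite connected $\tau$-stable set $S$ of periodic points, with tree $T$ and group $G$, and an element $g\in G$ inducing an automorphism $\gamma$ of $T$, such that one of the following holds:
\begin{enumerate}[a)]
\item $\gamma$ has no fixed point and $p=2$.
\item $\gamma$ has a fixed point, $n$ is even, and there is a non-zero $\gamma$-trace of length $n$.
\end{enumerate}
If $\gamma=1$, then $\tau^{(n-2)/2}$ fixes all points of $S$.
\end{lemma}

Proof: Let $t$ be the mesh trace. The points on the paths in its support form a finite $\tau$-stable set of periodic points. Let $S$ be a component of this set containing such a path $w$. Since $t$ vanishes on the paths that meet $S$ and leave it, its restriction to $S$ vanishes on the mesh ideal of $S$.

Lift $w$ to a path in $\Z T$. The lift runs from $\tau Z$ to $gZ$ for some point $Z$ and some $g\in G$. Put $h=g\tau^{-1}$, and define $\tilde t(v)=t(\pi v)$ for all paths $v$ of length $n$ from a point $Y$ of $\Z T$ to $hY$. Then
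\[
\tilde t(v_n\cdots v_1)=-\tilde t(h(v_1)\,v_n\cdots v_2)
\quad\text{and}\quad \tilde t(gv)=\tilde t(v).
\]
Rotating $n$ times gives $\tilde t(\tau v)=(-1)^n\tilde t(v)$.

Grade the points of $\Z T$ so that each arrow raises the degree by 1. Then $g$ raises the degree by $n-2$. If $\gamma=1$, this forces $g=\tau^{-(n-2)/2}$, which proves the last assertion.

Suppose $\gamma$ has no fixed point. By lemma \ref{dynkin} it is the reflection of a diagram $A_{2m}$. Then $n$ is odd and $g^2=\tau^{-(n-2)}$. We get $\tilde t(v)=\tilde t(g^2v)=-\tilde t(v)$ for all $v$, whence $p=2$.

Suppose $\gamma$ has a fixed point. Then it preserves the two colour classes of $T$, so $n$ is even and $\tilde t$ is $\tau$-invariant. The $\tau$-orbits of paths in $\Z T$ are the walks in $T$, and the mesh relations become the relations of $\Pi$. Hence $\tilde t$ induces a non-zero $\gamma$-trace.

\subsection{The reduction to one point}

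In this and the next two subsections $T$ is a Dynkin diagram, $\gamma$ is an automorphism with a fixed point, and $t$ is a $\gamma$-trace of even length $n\geq4$. We choose a fixed point $c$ as follows. For $T=A_m$ it is an end point if $\gamma=1$ and the middle point otherwise. For the types $D$ and $E$ it is the branch point.

The components of $T\setminus\{c\}$ are the \emph{arms}. Each arm gives a closed walk of length 2 in $c$, which we call its \emph{loop}. Let $B=e_c\Pi e_c$ be the algebra of closed walks in $c$.

\begin{lemma}\label{centre}
\begin{enumerate}[a)]
\item $B$ is generated by the loops. Their sum is zero, and the loop $x$ of an arm with $l$ points satisfies $x^{l+1}=0$.
\item $t(ux)=t(\gamma(x)u)$ holds for each loop $x$ and each $u\in B$.
\item $t(x^j)=0$ holds for all $j\geq1$ if $\gamma$ fixes the arm of $x$.
\item If $t$ vanishes on $B$, then $t=0$.
\end{enumerate}
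\end{lemma}

Proof: Number the points of an arm by $1,\ldots,l$, starting next to $c=0$. Let $a_i$ be the step from $i$ to $i+1$ and $a_i^*$ the reverse step. Put $x_i=a_i^*a_i$ for $i<l$ and $x_l=0$. The relations say $a_ia_i^*=-x_{i+1}$, so that $a_i^*x_{i+1}^ja_i=\pm x_i^{j+1}$. By descending induction, each closed walk in $i$ that stays within $\{i,\ldots,l\}$ is a power of $x_i$ up to sign, and $x_i^{l-i+1}=0$. This gives a). Part b) is obtained by rotating twice.

If $\gamma$ fixes the arm, one rotation gives $t(x_i^j)=\pm t(x_{i+1}^j)$. So all these values vanish, which proves c).

A walk from $i$ to $\gamma i$ that meets $c$ can be rotated into $B$. A walk from $i$ to $\gamma i$ that avoids $c$ lies in one arm, and this arm is fixed pointwise by $\gamma$. We rotate the walk until it starts in its point nearest to $c$. It then has the form $\pm x_{i'}^j$, and $t$ vanishes on it. This proves d).

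\subsection{The types $A$ and $D$}

\begin{proposition}\label{AD}
If $T=A_m$ and $\gamma=1$, then $t=0$. For $p\neq2$ the same holds for all $\gamma$ and all $T$ of type $A$ or $D$.
\end{proposition}

Proof: Put $j=n/2\geq2$. For $T=A_m$ and $\gamma=1$ there is at most one loop, and it is zero. For $T=A_m$ and $\gamma\neq1$ the two loops are $x$ and $\gamma x=-x$. Lemma \ref{centre} b) gives $t(x^j)=-t(x^j)$.

Let $T$ be of type $D$, and suppose that $\gamma$ fixes an arm of maximal length. The other two loops $x,y$ generate $B$ and satisfy $x^2=y^2=0$. So only the two alternating words $v=\cdots x$ and $v'=\cdots y$ with $j$ letters have to be considered. Lemma \ref{centre} c) gives
\[
t(v)+t(v')=t((x+y)^j)=0.
\]
Write $v=ux$. The word $\gamma(x)u$ is zero or equal to $v'$. Hence $t(v)=0$ or $t(v)=t(v')$, and in both cases $t$ vanishes.

It remains to treat $T=D_4$ with $\gamma$ of order 3. Put $y=\gamma x$ for some loop $x$. From $x^2=y^2=(x+y)^2=0$ we get $xy=-yx$, so all words with three or more letters vanish. Finally $t(yx)=t(y^2)=0$.

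\subsection{The type $E$}

\begin{proposition}\label{E}
Let $T$ be of type $E$ and $p\neq2$. If $t\neq0$, then $\gamma=1$ and $(p,n)$ is one of $(3,6)$, $(3,18)$, $(5,10)$.
\end{proposition}

Proof: First assume $\gamma\neq1$, so that $T=E_6$. Let $x,y$ be the loops of the two long arms, and put $s=x+y$ and $v=x-y$. These elements generate $B$, and $\gamma s=s$, $\gamma v=-v$. We have $s^2=0$, and the relations $x^3=y^3=0$ become
\[
v^3+svs=0,\qquad sv^2+vsv+v^2s=0.
\]
Moreover $t(us)=t(su)$ and $t(uv)=-t(vu)$. So $t$ vanishes on a word if $v$ occurs an odd number of times, or if some rotation of the word contains $s^2$. Walks of length greater than 10 vanish in $\Pi$, the Coxeter number being 12. Up to rotation we are left with the words $v^2$, $v^4$, $svsv$, $sv^2$ and $sv^4$.

Each of the first three is carried to itself by a rotation that moves exactly one $v$, so $t$ vanishes on them. We have $t(v^2s)=t(sv^2)=-t(vsv)$, so the second relation gives $t(sv^2)=0$. Finally $sv^4=-s^2vsv=0$. Thus $t=0$.

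Now assume $\gamma=1$. Then $B$ is generated by loops $x,y$ with
\[
x^2=y^3=z^5=0,\qquad\text{where } z=x+y.
\]
We have $t(uw)=t(wu)$ on $B$, and $t(x^j)=t(y^j)=t(z^j)=0$ for all $j\geq1$. So a word on which $t$ does not vanish is, up to rotation, a word in
\[
\alpha=yx\qquad\text{and}\qquad\beta=y^2x.
\]
We regard $\alpha$ and $\beta$ as free variables of weights 2 and 3, and $t$ as a linear form on $k\langle\alpha,\beta\rangle$ that is invariant under rotation. It is concentrated in weight $n/2$.

Let $C_j$ be the sum of all words in $\alpha,\beta$ of weight $j\geq2$. In $B$ the element $z^{j-1}x$ is the sum of $C_j$ and of words of the form $x\cdots x$. For $j\geq6$ this gives $xC_j=0$ and $t(C_j)=0$. Each non-empty word in $\alpha,\beta$ ends with $x$. Therefore $t$ vanishes on the two-sided ideal generated by
\[
C_6=\alpha^3+\beta^2,\qquad C_7=\alpha^2\beta+\alpha\beta\alpha+\beta\alpha^2,\qquad
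C_8=C_6\alpha+\alpha\beta^2+\beta\alpha\beta.
\]
We calculate modulo this ideal. Then $\alpha^3=-\beta^2$ is central, and $C_8$ and $C_7\beta$ give
\[
\beta\alpha\beta=\alpha^4,\qquad \beta\alpha^2\beta=0.
\]
Thus each $\beta\alpha^i\beta$ is a multiple of a power of $\alpha$, and it suffices to evaluate $t$ on the words $\alpha^i$ and $\alpha^i\beta$. We also have
\[
\alpha^8=\beta(\beta\alpha^2\beta)\beta=0,\qquad \alpha^4\beta=\beta\alpha\beta^2=-\beta\alpha^4 .
\]
The second identity gives $t(\alpha^i\beta)=0$ for $i\geq4$. The powers $\alpha^4,\ldots,\alpha^7$ are dealt with by
\begin{align*}
t(\alpha^4)&=t(\beta\alpha\beta)=t(\alpha\beta^2)=-t(\alpha^4),&
t(\alpha^5)&=-t(\alpha^2\beta^2)=-t(\beta\alpha^2\beta)=0,\\
t(\alpha^6)&=t(\alpha^2\beta\alpha\beta)=t(\beta\alpha^2\beta\alpha)=0,&
t(\alpha^7)&=t(\beta\alpha^3\beta\alpha)=t(\alpha^4\beta^2)=-t(\alpha^7).
\end{align*}
Next we expand $t(z^j)=0$ for $j=2,\ldots,7$. This gives
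\[
2t(\alpha)=3t(\beta)=2t(\alpha^2)=5t(\alpha\beta)=2t(\alpha^3)+3t(\beta^2)=7t(\alpha^2\beta)=0.
\]
Together with $t(C_6)=0$ we obtain $t(\alpha^3)=0$. From $t(C_7)=3t(\alpha^2\beta)=0$ we obtain $t(\alpha^2\beta)=0$. Finally $3t(\alpha^3\beta)=t(\alpha C_7)=0$.

So the only values that can be non-zero are $t(\beta)$ and $t(\alpha^3\beta)$ for $p=3$, and $t(\alpha\beta)$ for $p=5$. These words are walks of lengths 6, 18 and 10.

\subsection{The proof of theorem \ref{standard}}

We show first that all mesh traces of length $n\geq3$ vanish. Otherwise we choose $S$, $T$ and $\gamma$ as in lemma \ref{tree}.

In case c) of the theorem, $S$ has the form $\Z A_m/\langle\tau^r\rangle$ with finite $m$. So $T=A_m$ and $\gamma=1$, which contradicts proposition \ref{AD}.

In the cases a) and b) we have $p\neq2$. By propositions \ref{AD} and \ref{E}, the tree $T$ is of type $E$, we have $\gamma=1$ and $p\in\{3,5\}$, and $(n-2)/2$ is 2, 4 or 8. This excludes a), and it shows that $\tau^8$ fixes the points of $S$. By lemma \ref{dynkin}, each larger finite connected $\tau$-stable set of periodic points has a Dynkin tree containing $T$. So the periodic component containing $S$ has tree class $E_6$, $E_7$ or $E_8$. This excludes b).

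Thus $d$ is surjective modulo the mesh ideal for each $n\geq3$. By lemmas \ref{pres} and \ref{quadr} we can write $\hat\C=\PP/I$ with $I=I(r)$ and $r_X\equiv m_X \bmod J^3$. For $n\geq3$ we construct elements $f_n(a)\equiv a \bmod J^2$ parallel to the arrows such that
\[
\sum_a f_n(a)f_n(\sigma a)\in I+J^n
\]
holds for all non-projective $X$, the sum being taken over the arrows ending in $X$.

We start with $f_3(a)=a$. Given $f_n$, the sum above is congruent modulo $I+J^{n+1}$ to a linear combination $h_X$ of paths of length $n$. Choose $u$ with $d(u)_X\equiv-h_X$ modulo the mesh ideal for all $X$. The homogeneous part of degree $n$ of the mesh ideal lies in $I+J^{n+1}$, because $m_Y\in I+J^3$ for all $Y$. Since $2n-2\geq n+1$, the elements $f_{n+1}(a)=f_n(a)+u_a$ have the required property.

The $f_n(a)$ converge and define a substitution $\Phi$ with $\Phi(m_X)\in I$ for all $X$. By lemma \ref{pres} b) we have $\Phi(I(m))=I$. Hence $\Phi$ induces an isomorphism $\hat k(Q)\simeq\hat\C$.

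\section{The proof of the localization theorem}

Only one implication needs a proof. Write $\hat\C_1=\PP/I(r)$ and $\hat\C_2=\PP/I(s)$. Let $\PP^\circ\subseteq\PP$ be the completed path category of the full subquiver of periodic points. Let $\varepsilon:\PP\to\PP^\circ$ be the projection that annihilates all paths meeting a non-periodic point. Then $\C_1^\circ=\PP^\circ/I(\varepsilon r)$ and $\C_2^\circ=\PP^\circ/I(\varepsilon s)$.

\subsection{Matching the periodic terms}

An isomorphism $\C_1^\circ\simeq\C_2^\circ$ preserves the powers of the radical. Lifting the images of the arrows, we obtain a substitution of $\PP^\circ$ that maps $I(\varepsilon r)$ onto $I(\varepsilon s)$. We extend it to $\PP$ by fixing the remaining arrows and apply it to $r$. So we may assume $I(\varepsilon r)=I(\varepsilon s)$.

If $X$ is periodic and has a periodic neighbour, we can now write
\[
\varepsilon r_X=c_X\,\varepsilon s_X+\sum c_{v,w}\;v\,(\varepsilon s_Y)\,w .
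\]
Here $v,w$ are paths in $\PP^\circ$ that are not both trivial, and $c_X\neq0$. We replace $s_X$ by $c_Xs_X+\sum c_{v,w}\,vs_Yw$. For all other $X$ we have $\varepsilon r_X=0=\varepsilon s_X$, and we keep $s_X$. The new family is a system, and by lemma \ref{pres} b) it generates the same ideal as before. Thus we may assume $\varepsilon r=\varepsilon s$.

We now apply lemma \ref{quadr} to both systems, making the same choices at the periodic points. This preserves the equation $\varepsilon r=\varepsilon s$ and achieves $r_X\equiv s_X\equiv m_X \bmod J^3$.

\subsection{Removing the other terms}

Fix $n\geq3$. We claim that $d$ maps the families $u$ with $\varepsilon u=0$ onto the families $h$ of combinations of $\tau$-cycles with $\varepsilon h=0$. No reduction modulo the mesh ideal is made here.

If the claim fails, duality gives a non-zero function $t$ with finite support on the $\tau$-cycles that meet a non-periodic point. It satisfies (\ref{rot}) for all paths $w$ meeting a non-periodic point. Now $w$ meets a non-periodic point if and only if $w\cdot\sigma a$ does, and the same holds for $\sigma^{-1}a\cdot w$, whenever these paths are defined. So the extension of $t$ by zero is a trace. This contradicts lemma \ref{support}.

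Suppose now that $r\equiv s \bmod J^n$, and let $h$ be the part of degree $n$ of $s-r$. Then $\varepsilon h=0$, so $h=d(u)$ for some $u$ with $\varepsilon u=0$. The substitution $a\mapsto a+u_a$ does not change $\varepsilon r$, and it makes $r$ congruent to $s$ modulo $J^{n+1}$. The composites of these substitutions converge to a substitution carrying $r$ to $s$. This proves theorem \ref{local}.

\section{Algebras, orders and triangulated categories}

\subsection{Algebras}

Over a finite dimensional algebra all morphism spaces are finite dimensional. So $\hat\C$ is the category of indecomposables modulo $R^\infty$, and theorem \ref{standard} identifies it with $\hat k(Q)$. In particular the morphism spaces of $\hat k(Q)$ are finite dimensional, whence $\hat k(Q)=k(Q)$. This proves part a) of theorem \ref{appl}.

For part b) we treat one component at a time. It has countably many points. Lift the images of the arrows to morphisms $f(a)$ of modules. Then the elements $e_X=\sum f(a)f(\sigma a)$ lie in $R^\infty$. We have to change the $f(a)$ by elements of $R^\infty$ so that all $e_X$ vanish. This is a system of polynomial equations in countably many unknowns. As $k$ is uncountable, it has a solution if each finite subsystem has one \cite{La}.

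So fix a finite set $S$ of non-projective points, and let $M$ be the set of points occurring in their meshes. Put $N_1=R^\infty$. Let $N_{j+1}$ be the ideal spanned by the products $gh$ with $g\in N_j$ and with $h\in R^\infty$ ending in a point of $M$. The radical of the endomorphism algebra of $\bigoplus_{Y\in M}Y$ is nilpotent, so $N_j=0$ for large $j$.

Assume $e_X\in N_j$ for all $X\in S$. We claim that there are $u_a\in N_j$ with
\[
\sum_a\,\bigl(u_af(\sigma a)+f(a)u_{\sigma a}\bigr)=-e_X\qquad\text{for all }X\in S.
\]
Replacing $f(a)$ by $f(a)+u_a$ then moves these $e_X$ into $N_{j+1}$, and we are done after finitely many steps.

If the claim fails, there are linear forms $t_X$ on the spaces $N_j(\tau X,X)$, not all zero and vanishing for $X\notin S$, that satisfy the analogue of (\ref{rot}). In this analogue $w$ is any morphism in $N_j$ parallel to $a$, and the arrows are replaced by their images under $f$. The $f(b)$ starting in a point $Y$ form a source map. Since the morphism spaces are finite dimensional, each morphism in $R^\infty$ starting in $Y$ is the product of this source map and a morphism in $R^\infty$. The same then holds for $N_j$.

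Hence, for any $L$, each element of $N_j(\tau X,X)$ is a sum of terms $gf(v)$ with $g\in N_j$ and with paths $v$ of length $L$. Rotating $L$ times, we see that $t_X(gf(v))=0$ unless all points of $v$ lie in $\tau S$. In that case $f(v)=0$ for large $L$, by the nilpotence noted above. So all $t_X$ vanish, a contradiction.

\subsection{Orders and triangulated categories}

Let $\Lambda$ be a basic order of finite lattice type. The endomorphism algebra of the sum of its indecomposable lattices is a finitely generated $k[[t]]$-module. So it is separated and complete for the powers of its radical, and the indecomposable lattices form the category $\hat\C\simeq\hat k(Q)$. The projective points of $Q$ are the indecomposable projective lattices. Thus $\Lambda$ is recovered from the full subcategory of $\hat k(Q)$ supported by these points. This proves part c) of theorem \ref{appl}.

A Hom-finite Krull-Schmidt triangulated category with finitely many indecomposables has Auslander-Reiten triangles \cite{XZ,Am}, and its radical is nilpotent. So part d) follows in the same way as part a).

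\subsection{Concluding remarks}

Each of the primes 2, 3 and 5 has to be excluded in case a) of theorem \ref{standard}. The multiplicative preprojective algebra of type $E_8$ with parameter 1 has the form $\PP/I(r)$ for a system $r$ on $\Z E_8/\langle\tau\rangle$. Its finitely generated projective modules therefore form a Hom-finite $\tau$-category with this quiver. By \cite{Ka}, in these three characteristics it is not isomorphic to the mesh algebra.

Theorem \ref{local} reduces the classification in the exceptional characteristics to the periodic components, which can be treated independently of each other. For finite $Q$ what is left are deformed mesh algebras of Dynkin type; we do not enumerate their isomorphism classes here. This independence plays the part that the disjointness of non-deep contours plays for ray categories.

For representation-finite algebras the primes 3 and 5 are harmless by \cite{BGRS}. We do not know whether this is true for all finite dimensional algebras. By theorem \ref{standard} b), a counterexample would need a periodic component of tree class $E$ containing a module $X$ with $\tau^8X\simeq X$.

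\begin{thebibliography}{99}
\bibitem{Am} C. Amiot: On the structure of triangulated categories with finitely many indecomposables, Bull. Soc. Math. France 135 (2007).
\bibitem{Au} M. Auslander: Isolated singularities and existence of almost split sequences, in: Lecture Notes in Math. 1178, Springer 1986.
\bibitem{BGRS} R. Bautista, P. Gabriel, A. V. Roiter, L. Salmer\'on: Representation-finite algebras and multiplicative bases, Invent. Math. 81 (1985).
\bibitem{BES} J. Bia\l kowski, K. Erdmann, A. Skowro\'nski: Deformed preprojective algebras of generalized Dynkin type, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{mild} K. Bongartz: On mild contours in ray categories, arXiv preprint, 2012.
\bibitem{survey} K. Bongartz: On representation-finite algebras and beyond, arXiv:1301.4088.
\bibitem{BG} K. Bongartz, P. Gabriel: Covering spaces in representation theory, Invent. Math. 65 (1982).
\bibitem{BrG} O. Bretscher, P. Gabriel: The standard form of a representation-finite algebra, Bull. Soc. Math. France 111 (1983).
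\bibitem{DWZ} H. Derksen, J. Weyman, A. Zelevinsky: Quivers with potentials and their representations I, Selecta Math. 14 (2008).
\bibitem{HPR} D. Happel, U. Preiser, C. M. Ringel: Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules, in: Lecture Notes in Math. 832, Springer 1980.
\bibitem{IT} K. Igusa, G. Todorov: Radical layers of representable functors, J. Algebra 89 (1984).
\bibitem{Iy} O. Iyama: $\tau$-categories I: Ladders, Algebr. Represent. Theory 8 (2005).
\bibitem{Ka} D. Kaplan: Multiplicative preprojective algebras of Dynkin quivers, J. Pure Appl. Algebra 227 (2023).
\bibitem{La} S. Lang: Hilbert's Nullstellensatz in infinite-dimensional space, Proc. Amer. Math. Soc. 3 (1952).
\bibitem{LP} S. Liu, C. Paquette: Standard components of a Krull-Schmidt category, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{MOV} A. Malkin, V. Ostrik, M. Vybornov: Quiver varieties and Lusztig's algebra, Adv. Math. 203 (2006).
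\bibitem{Rcov} C. Riedtmann: Algebren, Darstellungsk\"ocher, \"Uberlagerungen und zur\"uck, Comment. Math. Helv. 55 (1980).
\bibitem{Rmany} C. Riedtmann: Many algebras with the same Auslander-Reiten quiver, Bull. London Math. Soc. 15 (1983).
\bibitem{Ri} C. M. Ringel: Tame algebras and integral quadratic forms, Lecture Notes in Math. 1099, Springer 1984.
\bibitem{Sch} T. Schedler: Zeroth Hochschild homology of preprojective algebras over the integers, Adv. Math. 299 (2016).
\bibitem{XZ} J. Xiao, B. Zhu: Locally finite triangulated categories, J. Algebra 290 (2005).
\end{thebibliography}

\end{document}
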